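\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Eigenvalues of kinetic Fokker-Planck operators]{Kinetic Fokker-Planck operators on closed manifolds: sectorial spectrum and failure of Weyl's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eigenvalues of the kinetic Fokker-Planck operator, the scalar part of Bismut's hypoelliptic Laplacian, on a closed Riemannian manifold of dimension $n$. They were known to lie in a cusp. We prove that they lie asymptotically in the sector $|\arg z|\le\pi/3$, and that this angle is optimal. The heat trace has a universal asymptotics, which predicts about $\lambda^{3n/2}$ eigenvalues of size at most $\lambda$. We show that this Weyl law is false. For analytic metrics the growth exponent of the counting function lies between $3n/2$ and $2n-1/2$. Flat tori attain the first value, and round spheres of dimension at least three attain the second.
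\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the oldest uses of small-time heat kernel asymptotics is to count eigenvalues. The model for this paper is the following classical statement.

\begin{thm}[Weyl, Minakshisundaram-Pleijel]\label{t:weyl}
Let $\mu_j$ be the eigenvalues of $-\Delta_g$ on a closed $n$-dimensional Riemannian manifold $(M,g)$. Then, for $t\to0$ and $\lambda\to\infty$,
\[
\sum_j e^{-t\mu_j}\sim\frac{\vol(M)}{(4\pi t)^{n/2}},\qquad
\#\{j\mid\mu_j\le\lambda\}\sim\frac{\vol(M)\,\lambda^{n/2}}{(4\pi)^{n/2}\Gamma(n/2+1)}.
\]
\end{thm}

The second formula follows from the first by a Tauberian argument, and there is a similar law for equiregular sub-Laplacians \cite{Met}. When a drift is needed to satisfy the H\"ormander condition, the operator is far from self-adjoint. Its eigenvalues are complex, and they may cancel in the heat trace.

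For such operators, H\'erau and Nier \cite{HerN} and Eckmann and Hairer \cite{EH} located the spectrum in a cusp
\begin{equation}\label{eq:cusp}
\{\re z\ge c|\im z|^{\nu}-C\},\qquad 0<\nu<1,
\end{equation}
see also \cite{HelN}. Bismut and Lebeau \cite{BL,Leb1,Leb2} did the same for the hypoelliptic Laplacian \cite{Bis} of a closed manifold. The geometric theory has been revisited in \cite{NSW,Vil}. In Euclidean space, Alphonse, Bouclet and L\'eautaud \cite{ABL} have recently constructed a short-time parametrix for the Fokker-Planck semigroup, together with a Tauberian theory for a class of operators containing its generator.

\medskip
Two basic questions have, to our knowledge, remained open. Do the eigenvalues really spread out in the cusp, which is contained in no sector of half-angle less than $\pi/2$? Is there an analogue of Theorem~\ref{t:weyl}? We answer both in the negative on closed manifolds. We also find the optimal sector and, for analytic metrics, the optimal bounds on the growth exponent.

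\subsection{The kinetic Fokker-Planck operator}
Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge1$, and let $V\in C^\infty(M,\R)$. We write $(x,v)$ for a point of $TM$, and $X$ for the geodesic vector field. On $L^2(TM)$, with the Liouville measure, consider
\begin{equation}\label{eq:K}
K=-X+\nabla V\cdot\nabla_v+\mc O,\qquad \mc O=-\Delta_v+\frac{|v|^2}{4}.
\end{equation}
The reflection $v\mapsto-v$ exchanges $K$ and $K^*$. The Kramers-Fokker-Planck operator is $K-n/2$, and any other value of the friction is reduced to this one by rescaling $g$.

The operator $K$ has compact resolvent. We list its eigenvalues $\lambda_j$ with algebraic multiplicity, and set
\[
N(\lambda)=\#\{j\mid\re\lambda_j\le\lambda\}.
\]
On a flat torus with $V=0$, the operator acts on the Fourier mode $e^{i\xi\cdot x}$ as $-\Delta_v+(v-2i\xi)^2/4+|\xi|^2$. The eigenvalues are $|\xi|^2+m_1+\dots+m_n+n/2$, with integers $m_i\ge0$. Hence in this case
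\begin{equation}\label{eq:torus}
N(\lambda)\sim\frac{\vol(M)\,\lambda^{3n/2}}{(4\pi)^{n/2}\Gamma(3n/2+1)}.
\end{equation}

\subsection{Main results and comments}
Throughout, $c$ and $C$ denote positive constants.

\begin{thm}\label{t:main}
Let $K$ be as in \eqref{eq:K}.
\begin{itemize}
\item[(a)] One has $\limsup_j|\arg\lambda_j|\le\pi/3$. If $V=0$, then $|\arg\lambda_j|\le\pi/3$ for every $j$.
\item[(b)] For $t\to0$, one has $\sum_je^{-t\lambda_j}\sim(4\pi)^{-n/2}\vol(M)\,t^{-3n/2}$.
\item[(c)] For large $\lambda$,
\[
c\Big(\frac{\lambda}{\log\lambda}\Big)^{3n/2}\le N(\lambda)\le
\begin{cases}C\lambda^{3/2}\log\lambda,&n=1,\\ C\lambda^{5n/2-1},&n\ge2.\end{cases}
\]
\item[(d)] If $n\ge2$ and $M$, $g$, $V$ are real analytic, then $N(\lambda)\le C\lambda^{2n-1/2}$.
\end{itemize}
\end{thm}

Item (b) suggests that \eqref{eq:torus} holds on every manifold. It does not.

\begin{thm}\label{t:sphere}
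Let $M$ be the unit sphere $S^n$ with $n\ge3$, and let $V=0$. Then, for large $\lambda$,
\[
c\lambda^{2n-1/2}\le N(\lambda)\le C\lambda^{2n-1/2}.
\]
Moreover $\limsup_j|\arg\lambda_j|=\pi/3$.
\end{thm}

We add three comments.

(i).~In every dimension $n\ge3$, the angle in (a), the lower exponent in (c) and the exponent in (d) are all optimal. The order of growth of $N$ depends on the geometry. For $n=1$, which is the Kramers equation in a periodic potential, the exponent is always $3/2$.

(ii).~The extra eigenvalues come from curvature. On a torus, free transport turns spatial oscillations into ever faster oscillations in $v$, which the diffusion destroys. On the sphere, Jacobi fields normal to a geodesic stay bounded, and much higher spatial frequencies survive. By (b), the corresponding eigenvalues cancel to leading order in the heat trace.

(iii).~Some points are left open. We do not prove the lower bound of Theorem~\ref{t:sphere} for $S^2$, or the convergence of $N(\lambda)/\lambda^{2n-1/2}$. We do not know whether the upper bound in (c) is attained by non-analytic data.

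\subsection{On the method}
Our starting point is the idea used by Barilari and Boarotto \cite{BB} to compute heat kernel coefficients in dimension two. Under the dilation that gives velocity, time and position the weights $1$, $2$ and $3$, the operator becomes a perturbation of the Kolmogorov operator. Its kernel is then close to an explicit Gaussian, and the perturbation is handled by Duhamel's formula.

Made uniform in the velocity, this blow-up gives (b). We then let the changes of variables become complex. If time and velocity are dilated so that the position stays fixed, the weight $3$ multiplies the diffusion by a cube, and this produces the angle $\pi/3$. Duhamel's formula in a frame with complex acceleration gives (d).

Several tools are borrowed. The splitting of Wiener space in Section~\ref{s:kernel} is in the style of Bismut \cite{Bis84}. Complex dilations are due to Aguilar and Combes \cite{AC}. Proving analyticity by a time-dependent change of variables is the parameter trick of \cite{Ang}. On the sphere we average along a periodic flow, as in Weinstein \cite{Wei} and, with non-unitary conjugations, Hitrik and Sj\"ostrand \cite{HS}. Detecting eigenvalues through an analytic singularity of a trace follows Sj\"ostrand's work on resonances \cite{Sj}.

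\subsection{Structure of the paper}
Section~\ref{s:kernel} compares the heat kernel with the Kolmogorov kernel. Section~\ref{s:sector} locates the spectrum, and Section~\ref{s:count} completes the proof of Theorem~\ref{t:main}. Section~\ref{s:sphere} contains the estimates on the sphere, from which Theorem~\ref{t:sphere} is deduced in Section~\ref{s:proof}.

\section{The fundamental solution and its blow-up}\label{s:kernel}

We use the following known facts, see \cite{Leb1,Leb2}, \cite[Chapters 3 and 15]{BL} and \cite{NSW}.

\begin{prop}\label{p:known}
The operators $K$ and $K^*$ are essentially maximal accretive on $C_c^\infty(TM)$ and have compact resolvent. The resolvent exists and is polynomially bounded outside a set of the form \eqref{eq:cusp}. For large $m$, the operator $K^{-m}$ is of trace class and maps $L^2$ to $L^\infty$. For $t>0$, the kernel $p_t$ of $e^{-tK}$ is in the Schwartz class.
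\end{prop}

Integration along the boundary of the cusp gives $\|K^me^{-tK}\|\le Ct^{-C}$ for $t\le1$. Consequently
\begin{equation}\label{eq:rough}
p_t\le Ct^{-C},\qquad 0<t\le1.
\end{equation}
By the Feynman-Kac formula, $p_t$ is the transition density of the process
\[
dx=v\,ds,\qquad Dv=-\nabla V\,ds+\sqrt2\,dB,
\]
killed at rate $|v|^2/4$. Here $D$ is the covariant differential.

\subsection{Comparison with the Kolmogorov kernel}
Let $b$ be the Brownian motion on $\R^n$ with generator $\Delta$, started at $0$. Set $\Pi b=(\int_0^1b_s\,ds,\,b_1)$. The Gaussian density $q$ of $\Pi b$ is the Kolmogorov kernel at time one. For $z=(x,v)$ and $z'=(x',v')$ with $x'$ near $x$, define
\[
\omega=\Big(\frac{\exp_x^{-1}x'-tv}{t^{3/2}},\ \frac{v''-v}{t^{1/2}}\Big),
\]
where $v''\in T_xM$ is the parallel transport of $v'$ along the short geodesic. If $x'$ is beyond the injectivity radius, put $|\omega|=\infty$.

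\begin{prop}\label{p:kernel}
For small $t$ and every $m$,
\[
p_t(z,z')\le\big(Ct^{-2n}e^{-c|\omega|^2}+C_mt^m\big)e^{-ct|v|^2}.
\]
Moreover $t^{2n}p_t(z,z')-q(\omega)\to0$ as $t\to0$, uniformly when $|v|/\sqrt t$ and $|\omega|$ are bounded.
\end{prop}

\begin{proof}
Since $p_t$ is continuous, it suffices to argue for almost every $z'$. Call a path \emph{good} if its speed stays at most $t^{-3/5}$.

We first discard the other paths. In time $t/2$, the speed changes by more than $r\ge1/2$ with probability at most $Ce^{-cr^2/t}$. Hence the process started at $z$ survives up to time $t/2$ with probability at most $Ce^{-ct|v|^2}$. For the same reason, the probability that it survives and exceeds the speed $t^{-3/5}$ is at most $Ce^{-ct^{-1/5}}$, uniformly in $z$.

Use \eqref{eq:rough} on the other half of the time interval, and time reversal if the speed is exceeded in the second half. The contribution of the paths that are not good is then bounded both by $Ct^{-C}e^{-ct^{-1/5}}$ and by $Ct^{-C}e^{-ct|v|^2}$. The geometric mean of these bounds gives the second term of the statement.

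For good paths we remove $\nabla V$ by Girsanov's theorem. In a parallel frame the velocity at time $ts$ is then $v+\sqrt t\,b_s$. Integrating the stochastic integral by parts, we see that the logarithm of the Girsanov factor is $O(\sqrt t\|b\|_\infty+t)$. Let $W$ be the product of this factor and the killing factor. Then
\[
W\le C\exp\big(-t|v|^2/8+Ct\|b\|_\infty^2\big).
\]

For $h\in C([0,1],T_xM)$, consider the curve issued from $x$ whose velocity in a parallel frame is $h$. Let $\Psi(h)$ be its final position and velocity, read in $T_xM\times T_xM$ as in the definition of $\omega$. The map $\Psi$ is smooth near $0$, uniformly in $x$. It satisfies $D\Psi(0)=\Pi$, and $\Psi(h)=(h,h)$ when $h$ is constant. The endpoint of our path is therefore given by
\[
\omega=t^{-3/2}\big(\Psi(tv+t^{3/2}b)-\Psi(tv)\big),
\]
and the path is good if and only if $\|tv+t^{3/2}b\|_\infty\le t^{2/5}$.

Write $b=\ell\zeta+\beta$, where $\zeta=\Pi b$, the map $\ell$ is linear, and $\beta$ is independent of $\zeta$. For fixed $\beta$ the good values of $\zeta$ form a convex set. On this set
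\[
\omega=\zeta+O(t^{2/5}\|b\|_\infty),\qquad \partial_\zeta\omega=\mathrm{Id}+O(t^{2/5}).
\]
So $\omega$ has at most one good preimage $\zeta_*$. In the variable $\omega$, the good paths have density
\[
\mathbb E\big[q(\zeta_*)\,W\,|\det\partial_\zeta\omega|^{-1};\ \zeta_*\text{ exists}\big].
\]
We have $|\omega|\le C\|b\|_\infty\le C(|\zeta_*|+\|\beta\|_\infty)$. Hence, for any small $\delta>0$ and small $t$, the integrand is at most
\[
C\exp\big(-c|\omega|^2-t|v|^2/8+\delta\|\beta\|_\infty^2\big).
\]
This is integrable by Fernique's theorem. The Jacobian of $z'\mapsto\omega$ is $t^{-2n}(1+o(1))$, and the upper bound follows.

Finally fix $\beta$, and let $|v|/\sqrt t$ and $\omega$ be bounded. Then $\zeta_*$ exists for small $t$, and $\zeta_*\to\omega$ and $W\to1$ uniformly. Dominated convergence gives the limit.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}(b)}
On the diagonal $\omega=(-v/\sqrt t,0)$. By Lidskii's theorem and Proposition~\ref{p:kernel},
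\[
\sum_je^{-t\lambda_j}=\int_{TM}p_t(z,z)\,dz\sim t^{-2n}\,t^{n/2}\vol(M)\int_{\R^n}q(w,0)\,dw.
\]
The last integral is the density of $b_1$ at the origin, which is $(4\pi)^{-n/2}$. \qed

\section{Complex dilations}\label{s:sector}

Let $\mc H^1$ be the form domain of $\mc O$, with $\|u\|_1^2=\langle\mc Ou,u\rangle$, and let $\mc H^{-1}$ be its dual. We work on the space
\[
\mc W=\{u\in\mc H^1\mid Xu\in\mc H^{-1}\},
\]
endowed with the graph norm.

\begin{lemma}\label{l:W}
The embedding $\mc W\subset L^2$ is compact, and $\re\langle Xu,u\rangle=0$ for $u\in\mc W$. If $\mc A:\mc H^1\to\mc H^{-1}$ is bounded and $\re\langle\mc Au,u\rangle\ge c\|u\|_1^2$, then $-X+\mc A:\mc W\to\mc H^{-1}$ is an isomorphism.
\end{lemma}

\begin{proof}
For $u\in C_c^\infty$ we have $\re\langle Ku,u\rangle=\|u\|_1^2$, hence $\|u\|_{\mc W}\le C\|Ku\|_{-1}$. Since $KC_c^\infty$ is dense in $L^2$, the operator $K$ maps the closure of $C_c^\infty$ in $\mc W$ onto $\mc H^{-1}$. Since $K^*C_c^\infty$ is dense too, $K$ is injective on $\mc W$. Thus $C_c^\infty$ is dense in $\mc W$, and $K:\mc W\to\mc H^{-1}$ is an isomorphism.

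Density gives $\re\langle Xu,u\rangle=0$. The estimate above then holds uniformly on the segment joining $K$ to $-X+\mc A$, and the method of continuity proves the last claim.

Finally, $\|(K^*)^{-1}f\|_1^2\le\|f\|\,\|(K^*)^{-1}f\|$, so $(K^*)^{-1}:L^2\to\mc H^1$ is compact. Its adjoint $K^{-1}:\mc H^{-1}\to L^2$ is compact as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(a)]
For real $s$, the dilation $u(x,v)\mapsto u(x,e^sv)$ preserves $\mc W$ and $\mc H^{\pm1}$. It conjugates $K$ to
\[
K_s=e^s(-X+\mc A_s),\qquad \mc A_s=-e^{-3s}\Delta_v+e^{s}\frac{|v|^2}4+e^{-2s}\nabla V\cdot\nabla_v .
\]
This formula defines a holomorphic family of bounded operators $\mc W\to\mc H^{-1}$. In the strip $|\im s|<\pi/6$ we have
\begin{equation}\label{eq:coer}
\re\langle\mc A_su,u\rangle\ge c_s\|u\|_1^2-C_s\|u\|^2,
\end{equation}
with $C_s=0$ if $V=0$. By Lemma~\ref{l:W}, the operator $K_s-\lambda_j$ is Fredholm of index zero in this strip. It is not invertible for any real $s$. By the analytic Fredholm theorem, it is not invertible for any $s$ in the strip.

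So for $|\theta|<\pi/6$ there is a nonzero $u\in\mc W$ with $K_{i\theta}u=\lambda_ju$. Pairing with $u$ and using \eqref{eq:coer}, we get
\[
\re(e^{-i\theta}\lambda_j)\ge-C_{i\theta}.
\]
Since $|\lambda_j|\to\infty$ and $\theta$ can be taken arbitrarily close to $\pm\pi/6$, both claims follow.
\end{proof}

\begin{remark}
The argument also applies to anharmonic oscillators on $\R^n$. Let $V$ be a homogeneous polynomial of degree $m>2$, positive outside the origin. The first sentence of Proposition~\ref{p:known} holds by \cite[Chapter 5]{HelN}. Replace $X$ by $v\cdot\nabla_x-\nabla V\cdot\nabla_v$, and use the dilation $(e^{2s/m}x,e^sv)$. It multiplies this field by $e^{(1-2/m)s}$, and the strip becomes $(3-2/m)|\im s|<\pi/2$. Thus every eigenvalue satisfies $|\arg\lambda_j|\le\pi m/(3m-2)$.
\end{remark}

\section{Counting the eigenvalues}\label{s:count}

By Theorem~\ref{t:main}(a), we have $|\lambda_j|\le C\re\lambda_j$. For upper bounds on $N$ we may therefore count eigenvalues in a disc. We use the time average
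\[
T_\tau=\frac1\tau\int_\tau^{2\tau}e^{-sK}ds.
\]
We also use that an operator $T$ with sub-Markovian kernel $k$ satisfies
\begin{equation}\label{eq:HS}
\|T\|_\HS^2\le\int_{TM}\sup_{z'}k(z,z')\,dz .
\end{equation}

\subsection{Proof of Theorem \ref{t:main}(c)}
Average the bound of Proposition~\ref{p:kernel} over $t\in[\tau,2\tau]$. The Gaussian in the position has width $\tau^{3/2}$, and its center moves by $\tau|v|$. The average therefore gains a factor $(1+|v|/\sqrt\tau)^{-1}$, and \eqref{eq:HS} gives
\[
\|T_\tau\|_\HS^2\le C+C\tau^{-2n}\int_{\R^n}\frac{e^{-c\tau|v|^2}}{1+|v|/\sqrt\tau}\,dv.
\]
This is $O(\tau^{1-5n/2})$ if $n\ge2$, and $O(\tau^{-3/2}|\log\tau|)$ if $n=1$. Every $\lambda_j$ with $|\lambda_j|\le1/(4\tau)$ yields an eigenvalue of $T_\tau$ of modulus at least $1/2$. By Schur's inequality there are at most $4\|T_\tau\|_\HS^2$ of these. This proves the upper bound.

Now take $t=R\lambda^{-1}\log\lambda$. By the upper bound, for $R$ large the eigenvalues with $\re\lambda_j>\lambda$ contribute $O(1)$ to the heat trace. Hence $N(\lambda)\ge ct^{-3n/2}$ by (b). \qed

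\subsection{Duhamel's formula in an accelerated frame}
In the rest of this section $M$, $g$ and $V$ are analytic. For a vector field with flow $\varphi_a$, we denote by $D\varphi_a$ the induced flow on $TM$.

\begin{lemma}\label{l:frame}
Let $Y$ be an analytic vector field on $M$, with flow $\varphi_a$. There is $C$ such that the following holds for small $t$. If $u=e^{-2tK}w$ and $\|w\|\le e^{8/t}\|u\|$, then
\[
\|u\circ D\varphi_a-u\|\le\big(C|a|t^{-2}+e^{-1/t}\big)\|u\|,\qquad |a|\le t^2 .
\]
\end{lemma}

\begin{proof}
Let $u(s)=e^{-sK}w$. The field $X$ preserves $|v|$. Hence $\hat u=e^{s|v|^2/10}u(s)$ satisfies
\[
\frac12\frac{d}{ds}\|\hat u\|^2+\|\nabla_v\hat u\|^2+\Big(\frac14-\frac1{10}-\frac{s^2}{25}\Big)\||v|\hat u\|^2\le Cs\langle|v|\hat u,\hat u\rangle,
\]
as one justifies by truncating the weight. It follows that
\begin{equation}\label{eq:weight}
\int_t^{2t}\|e^{t|v|^2/10}\nabla_vu(s)\|^2ds\le C\|w\|^2 .
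\end{equation}

Fix a smooth $\vartheta:[1,2]\to[0,1]$ that equals $0$ near $1$ and equals $1$ near $2$. For $\alpha\in[-1,1]$ and $s\in[t,2t]$, put $a(s)=\alpha t\vartheta(s/t)$ and
\[
u_\alpha(s,x,v)=u\big(s,\varphi_{a}(x),D\varphi_{a}(v-a'Y)\big).
\]
Then $u_\alpha(t)=u(t)$ and $u_\alpha(2t)=u\circ D\varphi_{\alpha t}$. The change of variables preserves the relation $\dot x=-v$ along the characteristics. Therefore
\[
(\partial_s+K+E_\alpha)u_\alpha=0,\qquad E_\alpha=-\mathrm{div}_v(e\nabla_v)+f\cdot\nabla_v+h,
\]
and $E_\alpha$ contains no derivative in $x$.

Write $g_a=\varphi_a^*g$. Then $e=g_a^{-1}-g^{-1}$ and $4h=g_a(v-a'Y,v-a'Y)-|v|^2$. The field $f$ has the form
\[
f=a\,f_2(v,v)+a'f_1(v)+a'^2f_0+a\tilde f_0+a''Y,
\]
where the tensors $f_2,f_1,f_0,\tilde f_0$ are analytic in $(a,x)$. The first term is a difference of Christoffel symbols. We have $|a|\le t$, $|a'|\le C$ and $|a''|\le C/t$. For small $t$, all coefficients thus extend holomorphically to $|\alpha|\le1$, with
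\begin{gather*}
|e|\le Ct,\qquad |h|\le C(t|v|^2+|v|+1),\\
|f|\le C(t|v|^2+1/t),\qquad |\mathrm{div}_vf|\le C(t|v|+1).
\end{gather*}

Let $\chi$ be a fixed cutoff function of $t|v|$, equal to $1$ for $t|v|\le20$. Define $\tilde E_\alpha$ by replacing $f$ with $\chi f$. Then $|\chi f|\le C/t$ and $|\mathrm{div}_v(\chi f)|\le C$.

Give $\mc H^1$ the norm $\langle(\mc O+\mu)u,u\rangle^{1/2}$, with $\mu=C_1t^{-2}$. For $C_1$ large and $t$ small, $\tilde E_\alpha:\mc H^1\to\mc H^{-1}$ has norm at most $1/2$. By the energy inequality, the forward solution operator of $\partial_s+K+\mu$ maps $L^2_s\mc H^{-1}$ to $L^2_s\mc H^1$ with norm at most $1$. It also maps $L^2_s\mc H^{-1}$ to $C_sL^2$ with a uniform bound. So the Duhamel series for
\[
(\partial_s+K+\tilde E_\alpha)\tilde u_\alpha=0,\qquad \tilde u_\alpha(t)=u(t),
\]
converges. The function $G(\alpha)=\tilde u_\alpha(2t)$ is holomorphic on the unit disc, and
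\[
G(0)=u,\qquad \|G(\alpha)\|\le Ce^{\mu t}\|w\|\le e^{C/t}\|u\|.
\]

For real $\alpha$ the coefficients are real, so the real part of $K+\tilde E_\alpha$ is at least $-C$. The difference $u_\alpha-\tilde u_\alpha$ solves the truncated equation with source $-(1-\chi)f\cdot\nabla_vu_\alpha$, which is supported in $|v|\ge20/t$. By \eqref{eq:weight},
\[
\|u\circ D\varphi_{\alpha t}-G(\alpha)\|\le e^{-9/t}\|w\|\le e^{-1/t}\|u\|,\qquad\alpha\in[-1,1].
\]
In particular $\|G\|\le2\|u\|$ on $[-1,1]$.

In each half-disc, the harmonic measure of the circular arc is $O(t)$ at points with $|\alpha|\le t$. The two-constants theorem gives $\|G(\alpha)\|\le C\|u\|$ at these points. By the Schwarz lemma, $\|G(\alpha)-u\|\le C|\alpha|t^{-1}\|u\|$ for $|\alpha|\le t$. Taking $\alpha=a/t$ ends the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}(d)}
Let $\mc E$ be the sum of the generalized eigenspaces with $|\lambda_j|\le\lambda$. Let $D=\dim\mc E$ and $t=\lambda^{-1/2}$.

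The operators $e^{-2tK}$ and $(1+K/\lambda)^{-1}$ are contractions of $\mc E$. Their determinants have modulus at least $e^{-2D/t}$ and $2^{-D}$. So the first has at most $D/4$ singular values below $e^{-8/t}$, and the second has at most $D/4$ below $1/16$. There is then a subspace $\mc E'$ of dimension at least $D/2$ whose elements satisfy the hypothesis of Lemma~\ref{l:frame} and
\begin{equation}\label{eq:Ku}
\|Ku\|\le17\lambda\|u\|,\qquad\text{hence}\qquad\langle\mc Ou,u\rangle\le17\lambda\|u\|^2 .
\end{equation}

Choose analytic vector fields $Y_1,\dots,Y_m$ that span every tangent space, for instance gradients of Laplace eigenfunctions. Let $\varphi^i$ be their flows, and let $\tau=\delta/\lambda$. Denote by $\mc M_\tau u$ the average of $u\circ D(\varphi^1_{a_1}\circ\dots\circ\varphi^m_{a_m})$ over $a\in[0,\tau]^m$. Set
\[
T=\mathbf 1_{\{|v|^2\le\lambda/\delta\}}\,T_\tau\,\mc M_\tau\,e^{\tau\Delta_v}.
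\]
Each of the four factors has norm at most $2$. By \eqref{eq:Ku} and Lemma~\ref{l:frame}, each moves a unit vector of $\mc E'$ by at most $C\sqrt\delta+Ce^{-1/t}$. Fix $\delta$ so small that $\|Tu\|\ge\|u\|/2$ on $\mc E'$ for large $\lambda$. Then $D\le8\|T\|_\HS^2$.

The kernel of $T$ describes three successive random moves. The first runs the diffusion up to a uniform time in $[\tau,2\tau]$. Its base point lands in any given ball of radius $C\tau$ with probability at most $C/(1+|v|)$. To see this, let $|v|\ge1$. Outside an event of probability $O(\tau/|v|^2)$, the velocity in the parallel frame stays within $|v|/10$ of $v$. The base curve then has length $O(\lambda^{-1/2})$, and it spends a time $O(\tau/|v|)$ in the ball.

The second move spreads the base point over a ball of radius $C\tau$, with density at most $C\tau^{-n}$. The third spreads the velocity with density at most $C\tau^{-n/2}$. By \eqref{eq:HS}, and since $n\ge2$,
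\[
D\le C\lambda^{3n/2}\int_{|v|^2\le\lambda/\delta}\frac{dv}{1+|v|}\le C\lambda^{2n-1/2}.
\]
This completes the proof of Theorem~\ref{t:main}. \qed

\section{The operator on the round sphere}\label{s:sphere}

From now on $M=S^n$, with $n\ge3$ and $V=0$.

\subsection{Reduction to a half-line}
The unit tangent bundle is $O(n+1)/O(n-1)$. We recall its harmonic analysis, see \cite{Gel}. The irreducible representations that occur are labelled by pairs of integers $l=(l_1,l_2)$ with $l_1\ge l_2\ge0$. Put $d=l_1-l_2$. By Weyl's formula the representation has dimension
\begin{equation}\label{eq:dim}
\dim l\ge c\,d\,l_1(l_1l_2)^{n-3}.
\end{equation}
The standard generators $E_{ij}$ of the Lie algebra act as skew-Hermitian matrices of norm at most $l_1$. The space $\mc V_l$ of $O(n-1)$-invariant vectors has dimension $d+1$. On it, consider
\[
A=iE_{12},\qquad\Lambda=-\sum_{j\ge3}E_{2j}^2,\qquad\Lambda'=-\sum_{j\ge3}E_{1j}^2 .
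\]
Here $E_{12}$ generates the geodesic flow, and $-\Lambda$ is the Laplacian of the fibers. The eigenvalues of $A$ are $k=-d,-d+2,\dots,d$. By the branching rule, those of $\Lambda$ and of $\Lambda'$ are $m(m+n-2)$ with $l_2\le m\le l_1$. The Casimir element gives
\[
A^2+\Lambda+\Lambda'=c_l:=l_1(l_1+n-1)+l_2(l_2+n-3).
\]

Set
\[
L^2=\frac{c_l}2+\frac{(n-1)(n-3)}4,\qquad B=\frac{\Lambda-\Lambda'}2,\qquad U(r)=\frac{L^2}{r^2}+\frac{r^2}4 .
\]
For large $l_1$, the number $L$ is comparable to $l_1$ and $\|B\|\le CdL$. Note also that $U\ge L$. Use polar coordinates with $r=|v|$, and conjugate by $r^{(n-1)/2}$. The isotypic component of $K$ becomes the sum of $\dim l$ copies of
\begin{equation}\label{eq:Kl}
K_l=H+\frac{B-A^2/2}{r^2},\qquad H=-\partial_r^2+U+irA,
\end{equation}
acting on $L^2(\R_+,\mc V_l)$. We only consider $L$ large and $d\le\eps L$, with $\eps$ small. Both operators are then defined by sectorial forms on $\{u\in H_0^1\mid ru\in L^2\}$.

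The operator $H$ is the direct sum of the scalar operators $H_k=-\partial_r^2+U+ikr$. We compare it with $P=\bigoplus_kP_k$, where $P_k=-\partial_r^2+U+|k|r$. Taking real and imaginary parts of the forms, we get
\begin{equation}\label{eq:PSP}
\|P^{1/2}(H+\mu)^{-1}P^{1/2}\|\le2,\qquad\mu\ge0 .
\end{equation}
Compare $P_k$ with the harmonic oscillator, with the Airy operator, and with the minimum of its potential. Its $m$-th eigenvalue is at least $c(L+m)$, and at least $c(|k|(L+m))^{2/3}$. Since $\sum_k\min\{j^{-2},(|k|j)^{-4/3}\}\le Cj^{-3/2}$, we obtain
\begin{equation}\label{eq:PHS}
\|P_k^{-1}\|_\HS^2\le CL^{-1},\qquad\|P^{-1}\|_\HS^2\le CL^{-1/2}.
\end{equation}
By \eqref{eq:PSP} and H\"older's inequality for Schatten norms, the last bound also holds for $(H+L)^{-1}$.

Let $T$ be an operator with Hilbert-Schmidt resolvent and eigenvalues $Lz_j$. We define
\begin{equation}\label{eq:F}
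F_T(y)=L^{1/2}\Tr\big[(T-Ly)^{-1}(T+L)^{-1}\big]=L^{-3/2}\sum_j\frac1{(z_j-y)(z_j+1)} .
\end{equation}

\subsection{The main term}
From now on $d$ is odd, so that $k\ne0$. Let $H^+=\bigoplus_{k>0}H_k$. Since $H_{-k}$ is the complex conjugate of $H_k$, we have $F_H=2\re F_{H^+}$ on the real axis.

\begin{lemma}\label{l:model}
Let $L\to\infty$, with $d\le L$ and $d/\sqrt L\to\kappa\in(0,\infty]$. Then, locally uniformly for $\re y<1/2$,
\[
F_{H^+}(y)\longrightarrow F_\kappa(y):=\int_0^\infty\Theta_\kappa(\tau)\,\frac{e^{\tau y}-e^{-\tau}}{y+1}\,d\tau,
\]
where
\[
\Theta_\kappa(\tau)=\frac1{4i\sqrt\pi\,\tau^{3/2}}\int_0^\infty e^{-\tau(\rho^{-2}+\rho^2/4)}\big(1-e^{-i\kappa\tau\rho}\big)\frac{d\rho}\rho .
\]
For $\kappa=\infty$ the term $e^{-i\kappa\tau\rho}$ is omitted.
\end{lemma}

\begin{proof}
In the Feynman-Kac formula for $\Tr e^{-tH_k}$, write the loop as $r+\beta_s$, where $r$ is its mean value. The phase is then exactly $e^{-iktr}$. Summing over $k=1,3,\dots,d$ gives
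\[
\Tr e^{-tH^+}=\frac1{\sqrt{4\pi t}}\int_0^\infty m_t(r)\,\frac{1-e^{-i(d+1)tr}}{2i\sin(tr)}\,dr,\qquad m_t(r)=\mathbb E\,e^{-\int_0^tU(r+\beta_s)ds},
\]
with $U=+\infty$ on the negative axis.

Put $t=\tau/L$ and $r=\rho\sqrt L$. Since $U$ is convex, $m_t(r)\le e^{-\tau(\rho^{-2}+\rho^2/4)}$, and $m_t(r)$ converges to this bound as $L\to\infty$. The geometric sum is at most $C/(tr)$ if $tr\le1$, and at most $L$ otherwise. In both cases it is at most $C\sqrt L\,(1/(\tau\rho)+\tau\rho)$. Therefore
\[
L^{-3/2}|\Tr e^{-\tau H^+/L}|\le C\tau^{-7/4}e^{-\tau/2},\qquad L^{-3/2}\Tr e^{-\tau H^+/L}\to\Theta_\kappa(\tau).
\]
The limit follows from dominated convergence, and from the Riemann-Lebesgue lemma when $\kappa=\infty$. It remains to integrate against $(e^{\tau y}-e^{-\tau})/(y+1)$.
\end{proof}

The function $\Theta_\infty$ is purely imaginary, so the two halves of $H$ cancel in the heat trace. They no longer cancel in $F_H(y)$ once $y$ enters the gap between them.

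\begin{lemma}\label{l:test}
There are $\eta\in C_c^\infty(0,2)$ and $\gamma\neq0$ such that
\[
\int\eta^{(2n)}(y)F_H(y)\,dy\to\gamma
\]
whenever $L\to\infty$, with $d\le L$ and $d/\sqrt L\to\infty$.
\end{lemma}

\begin{proof}
The numerical range of $H^+/L$ lies in the quadrant $\Sigma=\{\re y\ge1,\ \im y\ge0\}$. The resolvent identity and \eqref{eq:PHS} give
\[
|F_{H^+}(y)|\le C\Big(1+\frac{|y+1|}{\mathrm{dist}(y,\Sigma)}\Big).
\]
By Vitali's theorem, $F_\infty$ extends holomorphically to the complement of $\Sigma$, and $F_{H^+}\to F_\infty$ there. By the same bound, second primitives converge uniformly up to the real axis on bounded subsets of the lower half-plane. So $F_H$ converges on $(0,2)$, as a distribution, to $2\re F_\infty(y-i0)$.

It suffices to show that this limit is not a polynomial. If it were, the reflection principle would continue $F_\infty$ holomorphically across $y=1$. But for $y<1$,
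\[
i\frac d{dy}\big((y+1)F_\infty(y)\big)=\int_0^\infty i\Theta_\infty(\tau)\,\tau e^{\tau y}d\tau .
\]
The function $i\Theta_\infty$ is positive, and it behaves like $c\tau^{-2}e^{-\tau}$ at infinity. So the integral tends to $+\infty$ as $y\uparrow1$, a contradiction.
\end{proof}

\subsection{Bounds on the remainder term}
The relevant region is $r\approx\sqrt L$, where the gap between the two halves of $H$ has width of order $\sqrt L$. The term $B/r^2$ in \eqref{eq:Kl} can be as large as $\eps L$ there. We remove it by a non-unitary conjugation.

\begin{prop}\label{p:compare}
Let $\eps$ be small, let $L\ge L_0(\eps)$, and let $d\le\eps L$ be odd. Then $K_l$ has no eigenvalue in $[0,2L]$, and
\[
|F_{K_l}(y)-F_H(y)|\le C\sqrt\eps,\qquad y\in[0,2],
\]
with $C$ independent of $\eps$.
\end{prop}

\begin{proof}
\emph{Step 1: the resolvent of $H$.}
Let $\psi_0:\R_+\to[0,1]$ be smooth, equal to $1$ on $(0,1/4]$ and to $0$ on $[1/2,\infty)$. Put
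\[
\psi(r)=\psi_0\Big(\frac r{\sqrt L}\Big)+\frac1{20\sqrt L}.
\]
Define a positive operator $Q$, diagonal in $k$, by
\[
\|Qu\|^2=\int\psi\,(|u'|^2+U|u|^2)\,dr+\langle|A|u,u\rangle .
\]
Then $Q^2\le CP$, and
\begin{equation}\label{eq:Qlow}
L^{1/4}\|u\|+L^{-1/4}\|u'\|+L^{1/2}\|\psi u\|+\|Q(\psi u)\|\le C\|Qu\| .
\end{equation}

Let $f=(H_k-Ly)u$. Where $r\le\sqrt L/2$ we have $U-Ly\ge U/2$. Since $\psi''=O(1/L)$,
\begin{equation}\label{eq:real}
\re\langle f,\psi u\rangle\ge\frac12\int\psi\,(|u'|^2+U|u|^2)\,dr-\frac{\sqrt L}8\|u\|^2 .
\end{equation}
We also have $|\im\langle f,u\rangle|=|k|\int r|u|^2dr$. Let $m_k=\min\{L,|k|\sqrt L\}$, so that $m_k\ge\sqrt L$ and $m_k\ge|k|$. Treating $r\le\sqrt L/4$ and $r\ge\sqrt L/4$ separately, we see that $\psi U/2+|k|r\ge m_k/4$. Hence
\[
\re\langle f,\psi u\rangle+|\im\langle f,u\rangle|\ge c\big(\|Qu\|^2+m_k\|u\|^2\big).
\]
So $R_k=(H_k-Ly)^{-1}$ exists, with $\|R_k\|\le C/m_k$ and $\|QR_kQ\|\le C$.

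By \eqref{eq:Qlow} and \eqref{eq:real}, we also have $\|Qu\|^2\le C\|f\|^2/L+C(\sqrt L+|k|)\|u\|^2$. Therefore
\[
\|QR_k\|^2\le C\big(L^{-1}+k^{-2}L^{-1/2}\big).
\]
Write $R_k=(1+L(y+1)R_k)(H_k+L)^{-1}$, and use \eqref{eq:PSP} and $P_k\ge L$. This gives
\[
\|QR_kP_k^{-1/2}\|_\HS^2\le C\big(1+L\|QR_k\|^2\big)\|P_k^{-1}\|_\HS^2\le C\Big(1+\frac{\sqrt L}{k^2}\Big)\|P_k^{-1}\|_\HS^2 .
\]
We sum over $k$ using \eqref{eq:PHS}, and argue in the same way for the adjoint. For $R=(H-Ly)^{-1}$ we obtain
\begin{equation}\label{eq:R}
\|QRQ\|\le C,\qquad\|QRP^{-1/2}\|_\HS+\|P^{-1/2}RQ\|_\HS\le CL^{-1/4}.
\end{equation}

\emph{Step 2: averaging.}
Conjugation by $e^{i\theta A}$ rotates each pair $(E_{1j},E_{2j})$ by the angle $\theta$. So $B$ oscillates with frequency two, that is, $[A,[A,B]]=4B$. The Hermitian matrix $Z=-\frac i4[A,B]$ therefore satisfies
\[
[Z,A]=iB,\qquad 2\|Z\|=\|B\|\le C\eps L^2 .
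\]

Both $B$ and $Z$ are fixed quadratic polynomials in the $E_{ij}$. The commutator of $Z$ with a monomial of degree $m$ is a combination of monomials of degree $m+1$, whose coefficients have total size $O(m)$. Hence $\|\mathrm{ad}_Z^jB\|\le C^{j+1}j!\,L^{j+2}$.

For $j=1$ this can be improved. The function $s\mapsto e^{isZ}Be^{-isZ}$ is bounded by $C\eps L^2$ on $\R$, and its second derivative is bounded by $CL^4$. Landau's inequality gives $\|[Z,B]\|\le C\sqrt\eps L^3$.

Write $A^\sigma=e^{\sigma Z}Ae^{-\sigma Z}$, and define $B^\sigma$ similarly. Then $\partial_\sigma A^\sigma=iB^\sigma$. For $0\le\sigma\le CL^{-3/2}$ and $L\ge L_0(\eps)$, the commutator series yields
\begin{equation}\label{eq:taylor}
\|B^\sigma-B\|\le C\sqrt\eps\,\sigma L^3,\qquad\|A^\sigma-A-i\sigma B\|\le C\sqrt\eps\,\sigma^2L^3 .
\end{equation}

Now let $\sigma(r)=\chi(r)/r^3$. Here $\chi$ is a fixed cutoff function of $r/\sqrt L$, equal to $0$ for $r\le\sqrt L/8$ and to $1$ for $r\ge\sqrt L/4$. Multiplication by $e^{\pm\sigma Z}$ is bounded and preserves the form domain. Thus $K_l$ is similar to $e^{\sigma Z}K_le^{-\sigma Z}=H+E$, where
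\begin{align*}
E={}&\partial_r^2-(\partial_r-\sigma'Z)^2\\
&+ir(A^\sigma-A-i\sigma B)+\frac{B^\sigma-B}{r^2}-\frac{(A^\sigma)^2-A^2}{2r^2}\\
&+\frac{(1-\chi)B}{r^2}-\frac{A^2}{2r^2}.
\end{align*}
We claim that
\begin{equation}\label{eq:E}
\|Q^{-1}EQ^{-1}\|\le C\sqrt\eps .
\end{equation}
For the first line this follows from $\|\sigma'Z\|\le C\eps$ and \eqref{eq:Qlow}. The second line is supported in $r\ge\sqrt L/8$. Its norm is at most $C\sqrt{\eps L}$ by \eqref{eq:taylor}, so \eqref{eq:Qlow} applies again. The third line is bounded by $C\eps U$ for $r\le\sqrt L/4$, where $\psi\ge1$. Elsewhere it is bounded by $C\eps|A|$.

\emph{Step 3: the trace.}
For $s\in[0,1]$, let $R=(H+sE-Ly)^{-1}$ and $S=(H+sE+L)^{-1}$. By \eqref{eq:PSP}, \eqref{eq:R} and \eqref{eq:E}, their Neumann series converge when $\eps$ is small. The series show that \eqref{eq:R} holds for this $R$, and that $\|P^{1/2}SP^{1/2}\|\le C$. In particular
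\[
\|P^{-1/2}SQ\|_\HS\le C\|P^{-1}\|_\HS\le CL^{-1/4}.
\]
Since $R$ and $S$ commute,
\[
\frac d{ds}\Tr(RS)=-\Tr\Big[(Q^{-1}EQ^{-1})\,(QRP^{-1/2})\,(P^{1/2}SP^{1/2})\,\big(P^{-1/2}(R+S)Q\big)\Big].
\]
The right-hand side is $O(\sqrt\eps\,L^{-1/2})$. Integrating in $s$ and multiplying by $L^{1/2}$ proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{t:sphere}}\label{s:proof}

\subsection{The counting function}
The upper bound is Theorem~\ref{t:main}(d). For the lower bound, take $\eta$ and $\gamma$ from Lemma~\ref{l:test}. They do not depend on $\eps$. By Proposition~\ref{p:compare}, we can fix $\eps$ so that
\[
\Big|\int\eta^{(2n)}(y)F_{K_l}(y)\,dy\Big|\ge\frac{|\gamma|}2
\]
whenever $L$ is large and $d\in[\eps L/2,\eps L]$ is odd.

The Cauchy transform $\int\eta^{(2n)}(y)(z-y)^{-1}dy$ is bounded by $C(1+|z|)^{-2n}$ for all $z\notin[0,2]$. By \eqref{eq:F}, the eigenvalues $\mu$ of $K_l$ therefore satisfy
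\[
\sum_{\mu}(1+|\mu|/L)^{-2n}\ge cL^{3/2}.
\]
There are at least $c\lambda^2$ such labels $l$ with $L\in[\lambda,2\lambda]$. By \eqref{eq:dim}, each $K_l$ occurs at least $c\lambda^{2n-4}$ times in $K$. Hence
\[
\sum_j(1+|\lambda_j|/\lambda)^{-2n}\ge c\lambda^{2n-1/2}.
\]
By the upper bound, the terms with $|\lambda_j|>R\lambda$ contribute at most $CR^{-1/2}\lambda^{2n-1/2}$. For a large fixed $R$ we conclude that $N(R\lambda)\ge\frac c2\lambda^{2n-1/2}$.

\subsection{The angle}
Suppose that all but finitely many $\lambda_j$ lie in the sector $\Sigma_\alpha=\{|\arg z|\le\alpha\}$, with $\alpha<\pi/3$. Let $L\to\infty$ with $d$ odd and $d/\sqrt L\to\kappa<\infty$. The value of $\kappa$ is chosen below.

In this regime $\|P^{-1/2}(K_l-H)P^{-1/2}\|=O(L^{-1/2})$. By \eqref{eq:PSP} and \eqref{eq:PHS}, we have $\|(K_l+L)^{-1}\|_\HS^2\le CL^{-1/2}$, and $F_{K_l}(y)-F_H(y)\to0$ for $y<0$. The eigenvalues $Lz_j$ of $K_l$ have real part at least $L/2$, so they lie in $\Sigma_\alpha$ for large $L$.

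By Schur's inequality, the integrals of $|z+1|^{-2}$ against the measures $L^{-3/2}\sum_j\delta_{z_j}$ are bounded. Let $\nu$ be a vague limit of these measures. The functions $F_{K_l}$ form a normal family on $\re y<0$, so we may differentiate $(y+1)F_{K_l}(y)$ twice and pass to the limit. Lemma~\ref{l:model} gives
\begin{equation}\label{eq:stieltjes}
\int\frac{d\nu(z)}{(z-y)^3}=\int_0^\infty\tau^2e^{\tau y}\re\Theta_\kappa(\tau)\,d\tau,\qquad y<0 .
\end{equation}
The left-hand side is holomorphic outside $\Sigma_\alpha$.

We now find a singularity of the right-hand side. Up to a nonzero constant, $\re\Theta_\kappa$ is $\tau^{-3/2}\im I(\tau)$, where
\[
I(\tau)=\int_0^\infty e^{-\tau\phi(\rho)}\frac{d\rho}\rho,\qquad\phi(\rho)=\rho^{-2}+\frac{\rho^2}4+i\kappa\rho .
\]
Given $\theta\in(0,\pi/6)$, define $\varrho>0$, $\rho_0$ and $\kappa$ by
\[
\varrho^4=\frac{4\cos3\theta}{\cos\theta},\qquad\rho_0=\varrho e^{-i\theta},\qquad\kappa=\frac{2\sin3\theta}{\varrho^3}+\frac{\varrho\sin\theta}2 .
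\]
Then $\phi'(\rho_0)=0$, and the critical value is $z_0=3\rho_0^{-2}-\rho_0^2/4$. As $\theta\to\pi/6$ we have $\varrho\to0$, so $\arg z_0\to\pi/3$. Fix $\theta$ such that $\arg z_0>\alpha$.

Rotate the contour to $\rho=\rho_0s$ with $s>0$. The coefficients of $s^{-2}$, $s^2$ and $s$ in $\phi(\rho_0s)$ have positive real parts. So $\re\phi(\rho_0s)$ is strictly convex, with its minimum at $s=1$. Laplace's method gives
\[
I(\tau)=c_0\tau^{-1/2}e^{-\tau z_0}\big(1+O(1/\tau)\big),\qquad c_0\ne0,\quad\tau\to\infty .
\]
The right-hand side of \eqref{eq:stieltjes} is therefore holomorphic for $\re y<\re z_0$, and it is unbounded as $y\to z_0$ horizontally from the left.

The set $\{\re y<\re z_0\}\setminus\Sigma_\alpha$ is connected, so \eqref{eq:stieltjes} holds on it. Since $z_0\notin\Sigma_\alpha$, the left-hand side is bounded near $z_0$. This contradiction ends the proof of Theorem~\ref{t:sphere}. \qed

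\begin{thebibliography}{99}

\bibitem{AC} J.~Aguilar and J.-M.~Combes. A class of analytic perturbations for one-body Schr\"odinger Hamiltonians. \emph{Comm. Math. Phys.} 22 (1971).

\bibitem{ABL} P.~Alphonse, J.-M.~Bouclet and M.~L\'eautaud. Short-time parametrix for the Fokker-Planck semigroup and applications. arXiv:2607.13814 (2026).

\bibitem{Ang} S.~Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

\bibitem{BB} D.~Barilari and F.~Boarotto. Kolmogorov-Fokker-Planck operators in dimension two: heat kernel and curvature. arXiv:1709.08588 (2017).

\bibitem{Bis84} J.-M.~Bismut. \emph{Large deviations and the Malliavin calculus}. Birkh\"auser, 1984.

\bibitem{Bis} J.-M.~Bismut. The hypoelliptic Laplacian on the cotangent bundle. \emph{J. Amer. Math. Soc.} 18 (2005).

\bibitem{BL} J.-M.~Bismut and G.~Lebeau. \emph{The hypoelliptic Laplacian and Ray-Singer metrics}. Ann. of Math. Studies 167, Princeton University Press, 2008.

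\bibitem{EH} J.-P.~Eckmann and M.~Hairer. Spectral properties of hypoelliptic operators. \emph{Comm. Math. Phys.} 235 (2003).

\bibitem{Gel} S.~Gelbart. A theory of Stiefel harmonics. \emph{Trans. Amer. Math. Soc.} 192 (1974).

\bibitem{HelN} B.~Helffer and F.~Nier. \emph{Hypoelliptic estimates and spectral theory for Fokker-Planck operators and Witten Laplacians}. Lecture Notes in Math. 1862, Springer, 2005.

\bibitem{HerN} F.~H\'erau and F.~Nier. Isotropic hypoellipticity and trend to equilibrium for the Fokker-Planck equation with a high-degree potential. \emph{Arch. Ration. Mech. Anal.} 171 (2004).

\bibitem{HS} M.~Hitrik and J.~Sj\"ostrand. Non-selfadjoint perturbations of selfadjoint operators in 2 dimensions I. \emph{Ann. Henri Poincar\'e} 5 (2004).

\bibitem{Leb1} G.~Lebeau. Geometric Fokker-Planck equations. \emph{Port. Math.} 62 (2005).

\bibitem{Leb2} G.~Lebeau. \'Equations de Fokker-Planck g\'eom\'etriques II: estimations hypoelliptiques maximales. \emph{Ann. Inst. Fourier} 57 (2007).

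\bibitem{Met} G.~M\'etivier. Fonction spectrale et valeurs propres d'une classe d'op\'erateurs non elliptiques. \emph{Comm. Partial Differential Equations} 1 (1976).

\bibitem{NSW} F.~Nier, X.~Sang and F.~White. Global subelliptic estimates for geometric Kramers-Fokker-Planck operators on closed manifolds. Preprint (2024).

\bibitem{Sj} J.~Sj\"ostrand. A trace formula for resonances and application to semi-classical Schr\"odinger operators. \emph{S\'eminaire \'Equations aux D\'eriv\'ees Partielles}, \'Ecole Polytechnique, 1996--1997.

\bibitem{Vil} C.~Villani. On the kinetic Fokker-Planck equation in curved geometry. arXiv:2608.14904 (2026).

\bibitem{Wei} A.~Weinstein. Asymptotics of eigenvalue clusters for the Laplacian plus a potential. \emph{Duke Math. J.} 44 (1977).

\end{thebibliography}

\end{document}
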